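\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Example}[Definition]{Example}
\newtheorem{Remark}[Definition]{Remark}
\theoremstyle{plain}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\balpha}{\boldsymbol{\alpha}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\SL}{\mathbf{SL}}
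\newcommand{\GL}{\mathbf{GL}}
\newcommand{\fr}{\mathrm{free}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Indec}{Indec}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[McKay correspondence in dimension three]{A McKay correspondence for finite group schemes in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an arbitrary finite subgroup scheme of $\GL(V)$, where $\dim V=3$, that acts freely in codimension one.
We show that $V/G$ is log terminal if and only if $V$ is a projective $G$-module.
If the canonical class of $V/G$ is trivial, then this is also the criterion for the existence of a crepant resolution.

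In that case, we prove a derived McKay correspondence in which \emph{indecomposable} representations replace the simple ones.
The Euler number of every crepant resolution is the number of indecomposable representations of $G$.
The group scheme need be neither reduced nor linearly reductive.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The correspondence over the complex numbers}
For a finite subgroup $G$ of $\SL_3(\CC)$, the McKay correspondence consists of three statements.
\begin{enumerate}
\item The quotient $\CC^3/G$ has a crepant resolution $Y$.
This was first proven case by case by Ito, Markushevich, and Roan.
\item The Euler number of $Y$ is the number of simple representations of $G$.
\item The derived category of $Y$ is equivalent to that of $G$-equivariant sheaves on $\CC^3$.
\end{enumerate}
Bridgeland, King, and Reid \cite{BKR} proved all three at once for the $G$-Hilbert scheme.

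\subsection{Positive characteristic}
From now on, we work over an algebraically closed field $k$ of characteristic $p>0$.
Here, the natural objects are finite group \emph{schemes}, and two classes of them have been studied.

\subsubsection{Linearly reductive group schemes}
Liedtke \cite{Liedtke} established a McKay correspondence for finite and linearly reductive subgroup schemes of $\SL_2$.
Satriano and Usatine \cite{SU} proved statement (2) for linearly reductive group schemes in every dimension, under the assumption that a crepant resolution exists.

\subsubsection{Wild group schemes}
If $G$ is not linearly reductive, then each of the three statements can fail.
For $p\geq5$, the quotient of three-space by the cyclic group $\C_p$ acting with one Jordan block has no crepant resolution \cite{YasudaCyclic}.
For $p=3$, Yamamoto showed that small quotients by $\C_3\times\C_3$ are not log canonical \cite{YamamotoLC}.
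He also constructed crepant resolutions for certain monomial groups, and found the Euler number $6$ for the symmetric group on three letters \cite{YamamotoCrepant}.
Finally, the category of equivariant sheaves has infinite homological dimension.

Fan \cite{Fan} proposed to count indecomposable representations, and he proved a formula of this kind for semi-direct products of an abelian group of order prime to $p$ with $\C_p$.
We refer to \cite{TY} for metacyclic groups and to \cite{PRY} for quotients by $\balpha_p$.

In \cite[Sections 3, 4, 10, and 12]{YasudaOpen}, Yasuda asks for a representation-theoretic criterion for a quotient to be log terminal, for a criterion for the existence of a crepant resolution, for its Euler number, for a derived correspondence, and for an extension to group schemes.
In this article, we answer these questions in dimension three.

\subsection{Log terminal quotients}
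Let $V$ be a three-dimensional vector space and let $G\subset\GL(V)$ be a finite subgroup scheme.
We assume $G$ to be \emph{small}, that is, to act freely outside a subset of codimension at least two.
We set $S:=\Sym V^\vee$, $R:=S^G$, and $X:=\Spec R$.

\begin{Theorem}[Propositions \ref{prop: projective}, \ref{prop: not lc}, and \ref{prop: klt}]
\label{thm: klt}
The following are equivalent.
\begin{enumerate}
\item $X$ is log canonical.
\item $X$ is log terminal.
\item $V$ is a projective $G$-module.
\end{enumerate}
If they hold, then the set $\Indec(G)$ of isomorphism classes of indecomposable representations of $G$ is finite.
If $p\neq3$, then they hold if and only if $G$ is linearly reductive.
\end{Theorem}

\subsection{The McKay correspondence}
A representation $\rho$ of $G$ has a module of covariants $M_\rho:=(S\otimes\rho)^G$.
If $\Indec(G)$ is finite, then we set
$$
M\,:=\,\bigoplus_{\rho\in\Indec(G)}M_\rho
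\qquad\text{and}\qquad
\Lambda\,:=\,\End_R(M).
$$
Let $\pi:Y\to X$ be the blow-up of $X$ in these modules, which is the universal birational model on which the sheaves $\calT_\rho:=\pi^*M_\rho/\mathrm{torsion}$ are locally free.
We write $\calD(-)$ for the bounded derived category of coherent sheaves or of finitely generated modules, and $e(-)$ for the $\ell$-adic Euler number.

\begin{Theorem}[Sections \ref{sec: algebra} to \ref{sec: consequences}]
\label{thm: main}
Assume that $K_X$ is Cartier.
Then, $X$ has a crepant resolution if and only if $V$ is a projective $G$-module.
In this case:
\begin{enumerate}
\item $\Lambda$ is Cohen--Macaulay and of global dimension three, that is, it is a non-commutative crepant resolution of $R$.
\item $\pi:Y\to X$ is a projective crepant resolution, $\bigoplus_\rho\calT_\rho$ is a tilting bundle with endomorphism ring $\Lambda$, and the $\calT_\rho$ form a basis of $K_0(Y)$.
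\item Every crepant resolution $Y'\to X$, projective or not, satisfies
$$
\calD(Y')\,\cong\,\calD(\Lambda)
\qquad\text{and}\qquad
e(Y')\,=\,|\Indec(G)|.
$$
\end{enumerate}
\end{Theorem}

A finite and linearly reductive subgroup scheme of $\SL_3$ is small by \cite[Proposition 6.5]{LMM}, and it satisfies $\omega_R=\omega_S^G\cong R$.
Moreover, $\Lambda$-modules are then the same as $G$-equivariant $S$-modules.
This gives the following.

\begin{Corollary}
The three statements over $\CC$ hold for all finite and linearly reductive subgroup schemes of $\SL_3$ in every characteristic.
\end{Corollary}

In characteristic $3$, the theorem also covers constant groups of order divisible by $3$, non-reduced monomial group schemes, and extensions of diagonalisable group schemes by $\balpha_3$.
There is one further family, which comes from the theta group of the supersingular elliptic curve, see Example \ref{ex: Hesse}.

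\subsection{Methods and scope}
The central observation is that if $V$ is projective, then the residue field of $S$ can be resolved in finitely many steps by modules $S\otimes\rho$, using only sequences that split over $G$.
Together with Auslander's theorem on algebras of finite representation type, this bounds the global dimension of $\Lambda$.
The passage from $\Lambda$ to $Y$ is the argument of \cite{BKR} and of Van den Bergh \cite{VdB}.
We include it in a form that is valid in every characteristic.

Our results concern linear actions in dimension three, and they do not address the derived McKay conjecture in higher dimensions.
Smallness is also a real restriction, see Example \ref{ex: not small}.

\subsection{Organisation of this article}
\begin{enumerate}
\item[-] Section \ref{sec: quotients} collects facts on covariants and discrepancies.
\item[-] Section \ref{sec: subgroups} analyses the small subgroup schemes of $\GL_3$.
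\item[-] Section \ref{sec: algebra} establishes the homological properties of $\Lambda$.
\item[-] Section \ref{sec: derived} treats crepant resolutions and their derived categories.
\item[-] Section \ref{sec: consequences} computes Euler numbers and finishes the proofs.
\item[-] Section \ref{sec: examples} contains examples.
\end{enumerate}

\section{Quotients by small group schemes}
\label{sec: quotients}

In this section, we fix notation and we explain how to compute discrepancies on a quotient by a possibly non-reduced group scheme.

\subsection{Representations and covariants}
Representations are finite-dimensional.
They are modules over the group algebra $kG:=H^0(G,\OO_G)^\vee$.
We will use the following standard facts.
The algebra $kG$ is Frobenius, so that projective and injective modules coincide.
It is free over $kH$ for every subgroup scheme $H$.
The tensor product of a projective module with any module is projective.

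We set $U:=\Spec S$.
The ring $R$ is a normal graded domain of finite type, over which $S$ is finite.
The free locus of the action is a $G$-torsor over a smooth open subset $X^\fr\subset X$, whose complement has dimension at most one.
Being the kernel of a map $S\otimes\rho\to S\otimes\rho\otimes H^0(\OO_G)$, the module $M_\rho$ is reflexive.
It is locally free of rank $\dim\rho$ on $X^\fr$, and descent over $X^\fr$ gives
\begin{equation}
\label{eq: hom}
\Hom_R(M_\rho,M_\sigma)\,=\,\Hom_{S,G}(S\otimes\rho,S\otimes\sigma)\,=\,M_{\rho^\vee\otimes\sigma}.
\end{equation}

A non-zero left integral of $kG$ acts on $S$ by an $R$-linear map $T_G:S\to R$.
For a constant group, this is the trace.

\begin{Lemma}
\label{lem: canonical}
The map $T_G$ generates the $S$-module $\Hom_R(S,R)$, and there is a character $\chi$ of $G$ with $\omega_R\cong M_\chi$.
In particular, $K_X$ is $\QQ$-Cartier.
\end{Lemma}

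\begin{proof}
The first claim can be checked over $X^\fr$ and then, after trivialising the torsor.
There, it says that the integral is a Frobenius form on $H^0(\OO_G)$.
It follows that the reflexive hull of $S\otimes_R\omega_R$ is isomorphic to $\Hom_R(S,\omega_R)=\omega_S$.
Thus, it is a graded and equivariant free module of rank one, that is, a shift of some $S\otimes\chi$.
By descent, we find $\omega_R\cong M_\chi$.
Finally, $\chi$ has finite order.
\end{proof}

Since $R$ is graded, $K_X$ is Cartier if and only if $\omega_R\cong R$.

\subsection{Discrepancies}
Let $Z$ be a normal variety with $K_Z$ $\QQ$-Cartier.
We denote by $A_Z(v)$ the log discrepancy of a divisorial valuation $v$, with the convention $A_Z(cv)=cA_Z(v)$ for $c>0$.
Then, $Z$ is \emph{log terminal} (resp.\ \emph{log canonical}) if $A_Z(v)>0$ (resp.\ $\geq0$) for all $v$.
For an additive operator $T$ on $k(Z)$, we set
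$$
\ord_v(T)\,:=\,\inf_{f\neq0}\,\bigl(v(Tf)-v(f)\bigr).
$$
The next lemma is the Hurwitz formula with the trace replaced by another map, as in \cite{ST}.

\begin{Lemma}
\label{lem: Hurwitz}
Let $\varpi:Z\to Z'$ be a finite surjection of normal varieties with $K_{Z'}$ $\QQ$-Cartier.
Let $v$ be a divisorial valuation of $k(Z)$ and let $v'$ be its restriction to $k(Z')$.
\begin{enumerate}
\item If $T$ generates $\mathcal{H}om(\varpi_*\OO_Z,\OO_{Z'})$ over $\varpi_*\OO_Z$ and if $v$ is the only extension of $v'$, then
$$
A_{Z'}(v')\,=\,A_Z(v)-\ord_v(T).
$$
\item If $\varpi$ is \'etale in codimension one, then $A_{Z'}(v')\leq A_Z(v)$.
Equality holds if moreover $\varpi$ is Galois of degree prime to $p$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $u$ be a uniformiser of $\OO_v$, normalise $v(u)=1$, and let $r$ be the ramification index.
In (1), the ring $\OO_v$ is finite and free over $\OO_{v'}$.
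We write $T(f)=T_0(u^df)$, where $T_0$ generates $\Hom(\OO_v,\OO_{v'})$.
By duality, $T$ identifies $K_Z$ with $\varpi^*K_{Z'}$, and a generator of the canonical module of $\OO_{v'}$ pulls back to a section that vanishes to order $d$.
Comparing discrepancies gives
\begin{equation}
\label{eq: Hurwitz}
A_Z(v)\,=\,A_{Z'}(v')+d-(r-1).
\end{equation}
We have $T_0(u^n\OO_v)=\mathfrak{m}_{v'}^{\lfloor n/r\rfloor}$ for all $n$.
Thus, $\ord_v(T_0)=-(r-1)$ and $\ord_v(T)=d-(r-1)$.

In (2), equation \eqref{eq: Hurwitz} holds with $d$ the exponent of the different.
It satisfies $d\geq r-1$, with equality in the tame case.
\end{proof}

\section{Small subgroup schemes of $\GL_3$}
\label{sec: subgroups}

In this section, we attach a unipotent subgroup scheme $H$ to $G$.
We show that $V$ is projective if the length of $H$ divides $3$, and that $X$ is not log canonical otherwise.

\subsection{Structure}
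The choice of a nilpotent endomorphism $J$ of rank two and of a cyclic vector identifies $V$ with $k[x]/(x^3)$, such that $J$ is multiplication by $x$.
We let $\bN\subset\GL(V)$ be the group scheme whose points over a $k$-algebra $A$ are the maps
\begin{equation}
\label{eq: N}
f(x)\,\mapsto\,u(x)\,f(cx+b),
\end{equation}
where $u\in(A[x]/x^3)^\times$, $c\in A^\times$, and $b\in A$ satisfies $(cx+b)^3=0$ in $A[x]/x^3$.
The last condition means $b^3=0$ if $p=3$, and $b=0$ otherwise.

Let $\bU\subset\bN$ consist of the multiplications by those $u$ with $u(0)=1$.
If $p\geq3$, then $(a,a')\mapsto\exp(ax+a'x^2)$ identifies $\GG_a^2$ with $\bU$.
Here and below, $\exp(z):=1+z+z^2/2$.

\begin{Lemma}
\label{lem: structure}
Exactly one of the following holds.
\begin{enumerate}
\item[(I)] $G^\circ$ is diagonalisable.
\item[(II)] We have $p\geq3$, the nilpotent elements of $\Lie G$ form a line $kJ$ with $J$ of rank two, and $G\subset\bN$.
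\end{enumerate}
\end{Lemma}

\begin{proof}
The Lie algebra of the stabiliser of $w\in V$ is $\{\xi\in\Lie G\,|\,\xi w=0\}$.
Since $G$ is small, every non-zero element of $\Lie G$ has rank at least two.
We also have $\dim\Lie G\leq2$, since three independent elements would give non-trivial stabilisers along $\{\det(\xi_1w,\xi_2w,\xi_3w)=0\}$.

If $\Lie G$ has no non-zero nilpotent element, then $G^\circ$ contains no $\balpha_p$, and so it is diagonalisable by \cite[IV, \S3, 3.7]{DG}.
Otherwise, let $J\neq0$ be nilpotent.
It has rank two, and $p\neq2$ because $J^p\in\Lie G$ and $J^2$ has rank one.

Suppose that $\dim\Lie G=2$.
If $\Lie G$ is not abelian, then its ad-nilpotent elements form the derived algebra, which is therefore equal to $kJ$.
If it is abelian, then it lies in $k[J]$ and it contains a non-zero element $\lambda+\lambda'J^2$.
Its rank forces $\lambda\neq0$, and taking the $p$-th power shows $\Lie G=\langle1,J\rangle$.

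In all cases, the nilpotent elements form the line $kJ$, and every $g\in G(A)$ satisfies $gJg^{-1}=cJ+b$ for some $b,c\in A$.
Thus, $g$ normalises the algebra $A[x]/x^3$ and it is of the form \eqref{eq: N}.
\end{proof}

\begin{Definition}
In Case (I), we let $H$ be a $p$-Sylow subgroup of $G(k)$.
In Case (II), we set $H:=G\cap\bU$.
We denote the length of $H$ by $q$.
\end{Definition}

In Case (II), $H$ contains $\balpha_p=\{\exp(ax)\,|\,a^p=0\}$.
By Nagata's theorem, see \cite[IV, \S3, 3.6]{DG}, we have $q=1$ if and only if $G$ is linearly reductive.

\begin{Lemma}
\label{lem: case I}
Assume that we are in Case \emph{(I)} with $q>1$.
Then $p\geq3$, and one of the following holds.
\begin{enumerate}
\item $G^\circ$ consists of scalars, and $H\subset\bU$ for a suitable choice of $J$.
\item We have $p=q=3$, and $V$ is the sum of three distinct characters of $G^\circ$, which are permuted transitively by $H$.
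\end{enumerate}
\end{Lemma}

\begin{proof}
By smallness, every $1\neq h\in H$ acts with a single Jordan block.
Since $H$ has an element of order $p$, this excludes $p=2$.
Let us make $H$ upper triangular.
The $(1,2)$-entry is then an injective homomorphism $H\to k$, so $H$ is abelian.
Hence, it lies in the centraliser of $J:=h-1$, and thus in $\bU$.

Since $V$ is indecomposable under an element of order $p$, such an element permutes the weight spaces of $G^\circ$ transitively.
If there is more than one, then there are $p=3$ of them.
In this case, the kernel of the permutation action of $G(k)$ is diagonal, hence of order prime to $3$, and so $q=3$.
\end{proof}

\subsection{Projectivity and representation type}

\begin{Proposition}
\label{prop: projective}
The $G$-module $V$ is projective if and only if $q\in\{1,3\}$.
In this case, $\Indec(G)$ is finite.
\end{Proposition}

\begin{proof}
If $V$ is projective, then it is free over the local algebra $kH$, and so $q$ divides $3$.
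The case $q=1$ is clear, and we now assume $p=q=3$.

Let $G'\subset G$ be such that $k$ is a direct summand of the $G$-module $H^0(\OO_{G/G'})$.
Then, every $G$-module is a summand of the module induced from its restriction to $G'$.
Thus, it suffices to prove both claims for $G'$.

In Case (I), we take $G':=G^\circ\rtimes H$.
A $G'$-module splits according to the $H$-orbits of characters of $G^\circ$.
A free orbit supports one indecomposable module and a fixed character supports three.
By Lemma \ref{lem: case I}, the module $V$ is induced from a character of $G^\circ$, and so it is projective.

In Case (II), we have $H=\balpha_3$, and we take for $G'$ the kernel of $c:G\to\GG_m$.
Let $Z\subset G$ be the subgroup scheme of scalars.
The kernel of $b:G'\to\balpha_3$ is a finite subgroup scheme of $\GG_m\times\bU$, and thus equal to $Z\times H$.
If $b$ is trivial, then $G'=Z\times\balpha_3$ and $V$ is free over $k\balpha_3=k[J]/J^3$, so both claims hold.

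It remains to treat the case where $b$ is surjective.
Then, $P:=G'/Z$ is an extension of $\balpha_3$ by $H$.
We claim that
\begin{equation}
\label{eq: uniserial}
kP\,\cong\,k[t]/(t^9).
\end{equation}
The bihomomorphisms from $\balpha_3\times\balpha_3$ to $\balpha_3$ and to $\GG_m$ are $(b,b')\mapsto\lambda bb'$ and $(b,b')\mapsto\exp(\lambda bb')$ with $\lambda\in k$, respectively.
In particular, the alternating ones are trivial.

The commutator of $g\in G'$ with $\exp(ax)\in H$ is the scalar $\exp(a\,b(g))$.
Thus, $H$ is central in $P$.
The commutator of $P$ then factors through an alternating bihomomorphism $\balpha_3\times\balpha_3\to H$, so $P$ is commutative.
By the same formula, the commutator pairing $P\times P\to\GG_m$ of $G'$ is non-degenerate, so $P$ is isomorphic to its Cartier dual $P^D$.

The preimage in $G'$ of any $\balpha_3\subset P$ is commutative, and hence of the form $Z\times\balpha_3$.
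As $G$ contains only one $\balpha_3$, we find $P\not\cong\balpha_3^2$.
If $\Lie P$ had dimension two, then Frobenius would vanish on $P$.
By self-duality, so would Verschiebung, which gives the contradiction $P\cong\balpha_3^2$.
Thus, $\Lie P^D$ is one-dimensional, and $kP=H^0(\OO_{P^D})$ is as in \eqref{eq: uniserial}.

Now, $kG'$ is a product of nine-dimensional algebras, one for each character of $Z$.
After twisting by a power of $\det V$, such a character becomes the one by which $Z$ acts on $k$, on $V$, or on $V^\vee$.
The trivial character contributes $kP$, which has nine indecomposable modules.
The $G'$-module $V$ is simple, since the proper non-zero $J$-stable subspaces $(x)$ and $(x^2)$ are not stable under \eqref{eq: N} for $b\neq0$.
By dimension, the algebra belonging to $V$ is $\End_k(V)$, and similarly for $V^\vee$.
This proves both claims.
\end{proof}

\subsection{A divisor of negative log discrepancy}

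\begin{Proposition}
\label{prop: not lc}
If $V$ is not projective, then $X$ is not log canonical.
\end{Proposition}

\begin{proof}
By the above, either $q\geq p\geq5$, or $p=3$ and $q\geq9$.
In Case (I), the map $U/(G^\circ\times H)\to X$ is \'etale in codimension one.
By Lemma \ref{lem: Hurwitz}.(2), we may replace $G$ by $G^\circ\times H$.
In both cases, we then have $G\subset\bN$ and $H=G\cap\bU$.

Let $y_i\in V^\vee$ be the coefficient of $x^i$.
Let $v$ be the monomial valuation with
$$
v(y_0)=2,\qquad v(y_1)=1,\qquad v(y_2)=0.
$$
It is divisorial with $A_U(v)=3$.
It is invariant under $G(k)$, and $U/G(k)\to X$ is purely inseparable.
Thus, $v$ is the only extension of its restriction $v'$ to $k(X)$.
By Lemmas \ref{lem: canonical} and \ref{lem: Hurwitz}, we have
$$
A_X(v')\,=\,3-\ord_v(T_G).
$$
It remains to show $\ord_v(T_G)\geq4$.
Since $T_G$ is $k(X)$-linear, this can be tested on polynomials.

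A left integral of $kG$ spans a right ideal, on which the unipotent $H$ acts trivially.
As $kG$ is free over $kH$, we get $T_G=D\circ T_H$ for some $D\in kG$.
Under \eqref{eq: N}, the coefficient of $y_j$ in the transform of $y_i$ is divisible by $b^{j-i}$ if $j>i$.
Therefore, $D$ lowers the valuation of a polynomial by at most $2$ if $p=3$, and it does not lower it if $p\geq5$.

Next, we estimate $T_H$.
The subgroup $\{1+a'x^2\}$ of $\bU$ fixes a plane pointwise, and so it meets $H$ trivially.
Thus,
$$
H\,=\,\{\exp(ax+\varphi(a)x^2)\,|\,\psi(a)=0\}
$$
for additive polynomials $\psi$ of degree $q$ and $\varphi$ of degree at most $\delta:=q/p$.
It acts by the substitutions
$$
y_0\mapsto y_0,\qquad y_1\mapsto y_1+ay_0,\qquad y_2\mapsto y_2+ay_1+\bigl(\tfrac12a^2+\varphi(a)\bigr)y_0.
$$
A polynomial $f$ is sent to $\sum a^i\varphi(a)^jf_{ij}$ with $v(f_{ij})\geq v(f)+i+2j$.
The coefficient of $a^{q-1}$ is a translation invariant functional on $k[a]/\psi$, and so it is the integral of $kH$.
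Hence, only terms with $i+\delta j\geq q-1$ contribute to $T_H(f)$.
\begin{enumerate}
\item[-] If $p\geq5$ and $i+2j\leq3$, then $i+\delta j\leq\max(3,1+\delta)<q-1$.
Thus, $T_H$ raises valuations by at least $4$.
\item[-] If $p=3$, then $\delta\geq3$, and $i+2j\leq5$ implies $i+\delta j\leq1+2\delta<q-1$.
Thus, $T_H$ raises valuations by at least $6$.
\end{enumerate}
In both cases, we find $\ord_v(T_G)\geq4$.
\end{proof}

\section{The algebra of covariants}
\label{sec: algebra}

In this section, we assume that $V$ is projective, and we show that $\Lambda$ is Cohen--Macaulay and of finite global dimension.
We do not yet assume $K_X$ to be Cartier.

\subsection{Symmetric powers}
We write $S_d$ for the part of $S$ of degree $d$.
For $G=\C_3$, the next lemma is an instance of the periodicity of symmetric powers found by Almkvist and Fossum \cite{AF}.

\begin{Lemma}
\label{lem: symmetric}
\quad
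\begin{enumerate}
\item If $3\nmid d$, then $S_d$ is projective.
\item For all $d\geq0$, the kernel of the multiplication $S_d\otimes S_3\to S_{d+3}$ is projective.
\item If $\rho\otimes S_3$ is projective, then so is $\rho$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We may assume $p=3$, since otherwise all modules are projective.
By Euler's formula, $S_d$ is a summand of $V^\vee\otimes S_{d-1}$ if $3\nmid d$, which gives (1).
Since $\dim S_3=10$ is prime to $3$, the trivial module is a summand of $S_3\otimes S_3^\vee$, which gives (3).

Being a power of the maximal ideal, $S_{\geq3}$ has a linear minimal resolution
\begin{equation}
\label{eq: linear}
0\to S\otimes L_2(-5)\to S\otimes L_1(-4)\to S\otimes S_3(-3)\to S_{\geq3}\to0.
\end{equation}
Every syzygy is generated in a single degree, so this resolution is equivariant.
In degrees $4$ and $5$, it reads
\begin{gather*}
0\to L_1\to S_1\otimes S_3\to S_4\to0,\\
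0\to L_2\to S_1\otimes L_1\to S_2\otimes S_3\to S_5\to0.
\end{gather*}
By (1), the modules $L_1$ and $L_2$ are projective.
The kernel in (2) is thus the cokernel of an injection of projective modules, and such an injection splits.
\end{proof}

\subsection{Depth}

\begin{Proposition}
\label{prop: CM}
For every representation $\rho$, the $R$-module $M_\rho$ is Cohen--Macaulay.
In particular, $R$, $M$, and $\Lambda$ are Cohen--Macaulay.
\end{Proposition}

\begin{proof}
We choose a non-zero homogeneous $f\in R$ of degree $n>0$, whose zero locus meets $X\setminus X^\fr$ only in the origin.
We set $\overline{S}:=S/fS$.

For every simple representation $\sigma$, the graded $R$-module $H^1(G,\overline{S}\otimes\sigma)$ is finitely generated, as one sees from the standard complex.
It is killed by $f$ and it vanishes on $X^\fr$ by descent, so it has finite length.
Thus, $\overline{S}_d$ is injective, and hence projective, for $d\gg0$.

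Let $d\geq n$.
We apply Lemma \ref{lem: symmetric}.(2) to $d$ and to $d-n$.
By the snake lemma, the surjection $\overline{S}_d\otimes S_3\to\overline{S}_{d+3}$ has projective kernel.
By Lemma \ref{lem: symmetric}.(3) and descending induction, $\overline{S}_d$ is projective for all $d\geq n$.
Therefore, the sequence
$$
0\to S(-n)\xrightarrow{\,f\,} S\to\overline{S}\to0
$$
splits over $G$, and we obtain $M_\rho/fM_\rho=(\overline{S}\otimes\rho)^G$.
This is the kernel of a map $\overline{S}\otimes\rho\to\overline{S}\otimes\rho\otimes H^0(\OO_G)$ between modules of depth two at the origin, and so it has depth two.
Hence, the graded module $M_\rho$ has depth three.
The claim for $\Lambda$ follows from \eqref{eq: hom}.
\end{proof}

\subsection{Global dimension}
Let $W$ be the direct sum of all $\rho\in\Indec(G)$.
By \eqref{eq: hom}, the algebra $\Lambda=\End_{S,G}(S\otimes W)$ is non-negatively graded with $\Lambda_0=\End_G(W)$.
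The latter is the \emph{Auslander algebra} of $kG$, which has global dimension at most two, see \cite[Section VI.5]{ARS}.
Since $W\cong W^\vee$, we have $\Lambda\cong\Lambda^{\mathrm{op}}$.

\begin{Proposition}
\label{prop: gldim}
The algebra $\Lambda$ has finite global dimension.
\end{Proposition}

\begin{proof}
For a graded and equivariant $S$-module $N$, we consider the graded right $\Lambda$-module
$$
h(N)\,:=\,\Hom_{S,G}(S\otimes W,N)\,=\,\Hom_G(W,N).
$$
We call $N$ \emph{good} if $h(N\otimes\tau)$ has finite projective dimension for every representation $\tau$.
Modules of the form $S\otimes\rho$ are good, since $h$ sends them to projective modules.
If a short exact sequence splits over $G$ and two of its terms are good, then so is the third.

We claim that $k=S/S_{\geq1}$ is good.
The sequence \eqref{eq: linear} splits over $G$, since its first two terms are projective over $G$.
Thus, $S_{\geq3}$ is good.
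Next, let $Q$ be a projective representation, on which $S_{\geq1}$ acts by zero.
Tensoring $Q$ with the Koszul complex gives a resolution of $Q$ that splits over $G$, so $Q$ is good.
This applies to $S_1$ and $S_2$.
The sequences
$$
0\to S_{\geq d+1}\to S_{\geq d}\to S_d\to0
$$
split over $G$.
Taking $d=2,1,0$ shows in turn that $S_{\geq2}$, $S_{\geq1}$, and $k$ are good.

In particular, $\Lambda_0=h(k\otimes W)$ has finite projective dimension over $\Lambda$.
Every graded simple $\Lambda$-module is a shift of a $\Lambda_0$-module, which has a finite resolution by projective $\Lambda_0$-modules.
Thus, the graded simple modules have finite projective dimension over $\Lambda$.
This bounds the lengths of the minimal resolutions of all finitely generated graded modules.
An arbitrary finitely generated module admits a good filtration, and a resolution of its associated graded module lifts to a resolution with the same terms.
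\end{proof}

\begin{Remark}
\label{rem: K0}
By the last step, the classes of the projective modules indexed by $\Indec(G)$ generate $K_0(\calD(\Lambda))$.
Pairing them with the graded simple modules shows that they form a basis.
\end{Remark}

\section{Crepant resolutions and derived categories}
\label{sec: derived}

In this section, we assume that $V$ is projective and that $\omega_R\cong R$.
We first treat the blow-up $Y$ and then, an arbitrary crepant resolution.

\subsection{Duality}
The trace pairing is an isomorphism of bimodules $\Lambda\to\Hom_R(\Lambda,R)$, as can be checked on $X^\fr$.
By Propositions \ref{prop: CM} and \ref{prop: gldim}, it yields
\begin{equation}
\label{eq: duality}
\RHom_\Lambda(A,B)\,\cong\,\RHom_R\bigl(\RHom_\Lambda(B,A),R\bigr)
\end{equation}
for all $A,B\in\calD(\Lambda)$, see also \cite{IR, VdB}.
For finite-dimensional modules, this says
\begin{equation}
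\label{eq: CY}
\Ext^i_\Lambda(E,E')\,\cong\,\Ext^{3-i}_\Lambda(E',E)^\vee.
\end{equation}
Since $\Lambda$ is finite over $R$, its simple modules are finite-dimensional, and so its global dimension is three.

\subsection{The blow-up in the modules of covariants}
Explicitly, $Y$ is the reduced closure of $X^\fr$ in the fibre product over $X$ of the Grassmannians of rank $\dim\rho$ quotients of the $M_\rho$.
Thus, $\pi:Y\to X$ is projective and birational.
The algebra $\Lambda$ acts on the vector bundle $\calT:=\bigoplus_\rho\calT_\rho=\pi^*M/\mathrm{torsion}$.
We obtain functors
$$
\begin{array}{ll}
\Phi:\calD(Y)\to\calD(\Lambda), & \Phi(-)\,:=\,\RG(Y,\calT\otimes-),\\[2pt]
\Psi:\calD(\Lambda)\to\calD(Y), & \Psi(-)\,:=\,\calT^\vee\otimes^{\mathbf{L}}_\Lambda-,
\end{array}
$$
and $\Psi$ is left adjoint to $\Phi$.

We will use the following theorem of Bridgeland and Iyengar \cite{BI}.
Let $A$ be a noetherian local ring of dimension $d$ that contains a field.
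Let $0\to F_d\to\dots\to F_0\to0$ be a complex of finite free modules with homology of finite length, such that the residue field is a direct summand of $H_0$.
Then, $A$ is regular and $H_i=0$ for $i>0$.

\begin{Theorem}
\label{thm: BKR}
The morphism $\pi$ is a crepant resolution, $\Phi$ is an equivalence, and $\RHom_Y(\calT,\calT)=\Lambda$.
\end{Theorem}

\begin{proof}
\emph{Step 1: the fibres of $\calT$.}
Let $\epsilon\in\Lambda$ be the projection onto the summand $R\subset M$, so that $M=\Lambda\epsilon$.
For a closed point $y\in Y$, the module $E_y:=\calT\otimes k(y)$ is a quotient of $M$, and this quotient determines $y$.
It is generated by the one-dimensional space $\epsilon E_y$.
Hence, a non-zero map $E_y\to E_{y'}$ commutes with the maps from $M$ up to a scalar.
It is thus surjective, and then bijective by dimension.
This shows $\End_\Lambda(E_y)=k$ and $\Hom_\Lambda(E_y,E_{y'})=0$ for $y\neq y'$.

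Let $Z\subset Y$ be a subscheme of length two supported at $y$.
Then, $\Hom_\Lambda(E_y,\calT|_Z)$ is a non-zero ideal of $\epsilon\calT|_Z=\OO_Z$.
If it contained $1$, then $M\otimes_k\OO_Z\to\calT|_Z$ would be the constant quotient $E_y\otimes_k\OO_Z$, and $Z\to Y$ would be constant.
Thus, $\Hom_\Lambda(E_y,\calT|_Z)$ is one-dimensional.

\emph{Step 2: the kernel of $\Psi\Phi$.}
The functor $\Psi\Phi$ has kernel
$$
C\,:=\,\mathrm{pr}_1^*\calT^\vee\otimes^{\mathbf{L}}_{\Lambda\otimes_k\OO_{Y\times Y}}\mathrm{pr}_2^*\calT,
$$
and the counit is induced by evaluation $C\to\OO_\Delta$.
The $\Lambda\otimes_k\OO_Y$-module $\calT$ is flat over $Y$ with fibres of projective dimension at most three.
Thus, it locally has a projective resolution of length three, and $C$ is locally a complex of vector bundles in homological degrees $0,\dots,3$.

The derived fibre of $C$ at $(y,y')$ is dual to $\RHom_\Lambda(E_{y'},E_y)$.
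By Step 1 and \eqref{eq: CY}, it lies in degrees $1$ and $2$ if $y\neq y'$.
Away from the diagonal, $C$ is thus locally a map between two vector bundles, and its support is empty or of dimension at least five.
On the other hand, this support lies in $(Y\times_XY)\setminus\Delta\subset(Y\setminus X^\fr)^2$, which has dimension at most four.
Hence, $C$ is supported on the diagonal.

\emph{Step 3: smoothness.}
The complex $C|_{Y\times\{y\}}=\Psi(E_y)$ is supported at $y$.
By Step 1, its zeroth homology has a one-dimensional restriction to every subscheme of length one or two at $y$, and so it is $k(y)$.
By \cite{BI}, the variety $Y$ is smooth at $y$ and $\Psi(E_y)=k(y)$.
Thus, $C\to\OO_\Delta$ is an isomorphism, and $\Phi$ is fully faithful.

\emph{Step 4: equivalence.}
We complete the unit to a triangle $B\to\Lambda\to\Phi\Psi(\Lambda)$.
Then $\Psi(B)=0$, and so $\RHom_\Lambda(B,\Phi\Psi\Lambda)=0$.
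By \eqref{eq: duality}, the triangle splits and $B$ is a summand of $\Lambda$.
Since $B$ vanishes over $X^\fr$, it is zero.
As $\Lambda$ generates $\calD(\Lambda)$, the functor $\Phi$ is an equivalence.
Moreover, $\RHom_Y(\calT,\calT)=\Phi\Psi(\Lambda)=\Lambda$.

\emph{Step 5: crepancy.}
Passing to a summand, we get $\RG(Y,\calT^\vee)=\Hom_R(M,R)$, which is Cohen--Macaulay.
Grothendieck duality now gives $\Phi(\omega_Y)\cong M\cong\Phi(\OO_Y)$, and so $\omega_Y\cong\OO_Y$.
Thus, the exceptional divisor $K_Y-\pi^*K_X$ is principal, and hence zero.
\end{proof}

\subsection{Arbitrary crepant resolutions}
To reach all crepant resolutions without using flops, we adapt the full sheaves of Artin and Verdier \cite{AV}.
The difference is that we remove only part of the torsion.

\begin{Theorem}
\label{thm: all}
Let $f:Y'\to X$ be a proper and crepant birational morphism from a smooth variety.
Then, $\calD(Y')\cong\calD(\Lambda)$.
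\end{Theorem}

\begin{proof}
Smooth varieties that are properly birational over $X$ have isomorphic higher direct images of their structure sheaves \cite{CR}.
Thus, Theorem \ref{thm: BKR} gives $\RG(Y',\OO_{Y'})=R$.
The fibres of $f$ have dimension at most two, so $H^2(Y',-)$ is right exact.
In particular, it vanishes on globally generated sheaves.

\emph{Step 1: a full sheaf.}
We call a coherent sheaf \emph{negligible} if it is torsion and its $H^2$ vanishes.
This class is closed under quotients and extensions.
Let $\calA\subset f^*M$ be the largest negligible subsheaf and set $\calF:=f^*M/\calA$.
Then, $\calF$ has no non-zero negligible subsheaf, and $\Lambda$ acts on $\calF$.

A presentation of $M$ shows that $H^i(f^*M)=0$ for $i>0$, and so the same holds for $\calF$.
An $R$-torsion section of $\calF$ generates a negligible subsheaf and thus vanishes.
Hence, $H^0(\calF)$ is torsion-free, it contains the reflexive module $M$, and it agrees with $M$ in codimension one.
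We conclude $\RG(\calF)=M$.
Since $\End(\calF)$ embeds into $\Hom(f^*M,\calF)=\Lambda$, we also get $\End(\calF)=\Lambda$.

In the triangle $K\to\mathbf{L}f^*M\to\calF$, the complex $K$ lies in degrees $\leq0$ with $\mathcal{H}^0(K)=\calA$.
Thus, $\Hom(K,\calF)=\Hom(\calA,\calF)=0$, and we obtain an injection
\begin{equation}
\label{eq: ext1}
\Ext^1_{Y'}(\calF,\calF)\,\hookrightarrow\,\Ext^1_R(M,M).
\end{equation}

\emph{Step 2: vanishing of extensions.}
Let $D:=\RHom_R(-,R)$.
Since $f$ is crepant, the analogue of \eqref{eq: duality} holds in $\calD(Y')$.
In particular, $E:=\RHom(\calF,\calF)$ satisfies $E\cong DE$.
The composition $\Lambda\to E\cong DE\to D\Lambda$ is a map of reflexive modules that is bijective in codimension one.
Hence, $E\cong\Lambda\oplus N$ with $N:=\tau_{>0}E$, and $N\cong DN$.

Suppose that $N\neq0$.
We localise at a generic point $\mathfrak{p}$ of its support, which has height $d\in\{2,3\}$.
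Then, $H^i(N)$ is Matlis dual to $H^{d-i}(N)$.
It follows that $H^1(N)=\Ext^1(\calF,\calF)$ is non-zero and of finite length.

If $d=3$, then we choose $0\to\Omega\to R^m\to M\to0$ and obtain
$$
0\to\Lambda\to M^m\to\Hom_R(\Omega,M)\to\Ext^1_R(M,M)\to0.
$$
The first two terms have depth three and the third has depth at least two.
Thus, the last one has no non-zero submodule of finite length, which contradicts \eqref{eq: ext1}.

If $d=2$, then the exceptional prime divisors with image $V(\mathfrak{p})$ have fibres of dimension at most one over $X$.
Subsheaves of $\calF$ supported on their union are negligible.
Thus, $\calF$ is torsion-free on the regular surface $Y'\times_X\Spec R_\mathfrak{p}$.
There, $H^0(\calF^{\vee\vee})=M_\mathfrak{p}$ and $H^1(\calF)=0$ force $\calF=\calF^{\vee\vee}$, so $\calF$ is locally free.
By duality, $\RG(\calF^\vee)=DM_\mathfrak{p}$ lies in degree zero.
As $\calF\otimes\calF^\vee$ is a quotient of a sum of copies of $\calF^\vee$, its $H^1$ vanishes.
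This is again a contradiction, and so $\RHom(\calF,\calF)=\Lambda$.

\emph{Step 3: generation.}
By Step 2, the sheaf $\calF$ defines a fully faithful functor $\calD(\Lambda)\to\calD(Y')$ with right adjoint $\RHom(\calF,-)$.
By duality, its image is a direct factor of $\calD(Y')$.
Objects of the complementary factor vanish at the generic point, so they cannot be summands of line bundles.
Thus, the image contains all line bundles, and these generate the derived category of a smooth variety.
\end{proof}

\section{Euler numbers and log terminality}
\label{sec: consequences}

In this section, we complete the proofs of the two theorems from the introduction.

\subsection{The Euler number}
We use a decomposition of the diagonal in the manner of Ellingsrud and Str{\o}mme \cite{ES}.

\begin{Proposition}
\label{prop: Euler}
Assume that $V$ is projective and that $K_X$ is Cartier.
Then, every crepant resolution of $X$ has Euler number $|\Indec(G)|$.
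\end{Proposition}

\begin{proof}
By motivic integration, all crepant resolutions have the same Euler number, see \cite[Sections 2.2 and 4]{YasudaOpen}.
Thus, it suffices to treat $Y$.
The grading gives a $\GG_m$-action on $Y$ and on $\calT$.
The fixed locus $F$ is smooth and lies over the origin, so it is projective, and we have $e(Y)=e(F)$.

The functors $\Phi$ and $\Psi$ are also inverse equivalences between equivariant sheaves and graded modules.
Thus, $K_0^{\GG_m}(Y)$ is free of rank $|\Indec(G)|$ over $\ZZ[t^{\pm1}]$.
By the localisation theorem \cite{Thomason}, restriction is an isomorphism
$$
K_0^{\GG_m}(Y)\otimes_{\ZZ[t^{\pm1}]}\QQ(t)\,\cong\,K_0(F)\otimes\QQ(t).
$$
Hence, $K_0(F)$ has rank $|\Indec(G)|$.

The graded simple modules over $\Lambda\otimes_k\Lambda^{\mathrm{op}}$ are tensor products of simple modules, and so they have finite projective dimension.
Thus, $\Lambda$ has a finite graded resolution by projective bimodules.
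Since $C\cong\OO_\Delta$, this gives an equivariant resolution of $\OO_\Delta$ by sums of twists of the bundles $\calT_\rho^\vee\boxtimes\calT_\sigma$.
The restriction of $[\OO_\Delta]$ to $F\times F$ is
$$
[\OO_{\Delta_F}]\cdot\mathrm{pr}_1^*\lambda_{-1}(N_{F/Y}^\vee),
$$
and the second factor is invertible over $\QQ(t)$.
Therefore, $[\OO_{\Delta_F}]$ is a linear combination of exterior products over $\QQ(t)$, and hence over $\QQ$.

We write $[\OO_{\Delta_F}]=\sum a_i\boxtimes b_i$.
Then, the classes $\mathrm{ch}(b_i)$ span $H^*(F,\QQ_\ell)$, and every $z\in K_0(F)\otimes\QQ_\ell$ equals $\sum\chi(F,z\,a_i)\,b_i$.
By Riemann--Roch, the Chern character $K_0(F)\otimes\QQ_\ell\to H^*(F,\QQ_\ell)$ is thus bijective, and $e(F)=|\Indec(G)|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
If $X$ has a crepant resolution, then it is log terminal, and $V$ is projective by Proposition \ref{prop: not lc}.
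Conversely, let $V$ be projective.
Claim (1) follows from Propositions \ref{prop: CM} and \ref{prop: gldim} and from \eqref{eq: CY}.
Claim (2) is Theorem \ref{thm: BKR} together with Remark \ref{rem: K0}.
Claim (3) is Theorem \ref{thm: all} together with Proposition \ref{prop: Euler}.
\end{proof}

\subsection{Arbitrary canonical class}
The next result is the remaining implication of Theorem \ref{thm: klt}.

\begin{Proposition}
\label{prop: klt}
If $V$ is projective, then $X$ is log terminal.
\end{Proposition}

\begin{proof}
Let $G_1$ be the kernel of the character $\chi$ from Lemma \ref{lem: canonical}, and set $X_1:=U/G_1$.
We have $G/G_1\cong\bmu_{p^s}\times\bmu_m$ with $p\nmid m$, and $X_1\to X$ is a torsor under this group scheme over $X^\fr$.
There, $\omega_{X_1}$ is isomorphic to the pull-back of $\omega_X\cong M_\chi$, and so it is trivial.
Since $G_1$ is small and $V$ is projective over $G_1$, the variety $X_1$ has a crepant resolution and is log terminal.

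The map $X_1\to X_2:=X_1/\bmu_{p^s}$ is purely inseparable.
Lemma \ref{lem: Hurwitz}.(1) applies to it with $T$ the projection onto the invariants.
Since $T(1)=1$, we have $\ord_v(T)\leq0$ for all $v$, and so $X_2$ is log terminal.
By Lemma \ref{lem: Hurwitz}.(2), so is $X=X_2/\bmu_m$.
\end{proof}

\section{Examples}
\label{sec: examples}

In this section, we illustrate the correspondence in characteristic $3$, and we show what goes wrong without smallness.

\begin{Example}[Constant groups]
Let $p=3$.
The group $\C_3$, acting by permutations, has three indecomposable representations.
The symmetric group on three letters, acting by permutations twisted by the sign, has six.
These are the Euler numbers found in \cite{YasudaCyclic} and \cite{YamamotoCrepant}.
\end{Example}

\begin{Example}[Extensions by $\balpha_3$]
Let $p=3$ and let $\balpha_3$ act by $\exp(ax)$.
The invariants are generated by $y_0$, $w:=y_1^3$, $z:=y_2^3$, and $s:=y_1^2+y_0y_2$, subject to
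$$
s^3\,=\,w^2+y_0^3z.
$$
Let $D$ be a finite diagonal group scheme that acts on the $y_i$ by characters $\lambda_i$ with $\lambda_1^2=\lambda_0\lambda_2$, and assume that $G:=\balpha_3\rtimes D$ is small.
The residue form of this hypersurface has weight $\lambda_1\lambda_2^2$.
Thus, $X$ has a crepant resolution if and only if $\lambda_1\lambda_2^2=1$, and its Euler number is then three times the length of $D$.
This condition differs from $G\subset\SL_3$, which reads $\lambda_1^3=1$.
\end{Example}

\begin{Example}[The supersingular Heisenberg group]
\label{ex: Hesse}
Let $E$ be the supersingular elliptic curve in characteristic $3$, with origin $o$.
Let $V:=H^0(E,\OO_E(3o))$, and let $G$ be the intersection of $\SL(V)$ with the theta group of $\OO_E(3o)$.
We have a central extension
$$
1\to\bmu_3\to G\to E[3]\to1,
$$
whose commutator is the Weil pairing.
Thus, $G$ is infinitesimal of length $27$ and it has no non-trivial characters.

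The module $V$ has no one-dimensional subquotient, and so it is simple.
Decomposing according to the characters of $\bmu_3$, we find
$$
kG\,\cong\,k[t]/(t^9)\,\times\,\End_k(V)\,\times\,\End_k(V^\vee).
$$
In particular, $V$ is projective.
The subgroup scheme $\balpha_3\subset E[3]$ lifts to $G$, and $V$ is free over it.
Hence, $\Lie G=\langle1,J\rangle$ with $J$ of rank two, and $G$ acts freely outside the line $\ker J$.

By Theorem \ref{thm: main}, the quotient $V/G$ has a crepant resolution with Euler number $9+1+1=11$.
This is also the number of simple representations of the Heisenberg group of order $27$ over $\CC$.
Its nine characters are replaced here by the nine modules $k[t]/(t^i)$, whereas $G$ has only three simple representations.
\end{Example}

\begin{Example}[A group scheme that is not small]
\label{ex: not small}
Let $p$ be odd and let $G\subset\SL_3$ be the Frobenius kernel of the special orthogonal group of $s:=y_1^2-y_0y_2$.
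The invariants are generated by $s$ and by the $z_i:=y_i^p$, subject to
$$
z_0z_2\,=\,z_1^2-s^p.
$$
This singularity is factorial, since the right hand side is irreducible.
It is terminal, since it is resolved by successive blow-ups of double points, each of which has discrepancy one.
Thus, it is Gorenstein and log terminal but has no crepant resolution.
By Theorems \ref{thm: klt} and \ref{thm: main}, this cannot happen for a small group scheme.
\end{Example}

\end{document}
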